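\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}
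\DeclareMathOperator{\sing}{sing}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\title{K-stability and singularities of Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a klt Fano complete intersection of dimension $n$ and arbitrary codimension, whose index is at most $n/(4\log n)$ or at most the smallest degree of its equations. We prove that the K-semistability of $X$ is decided at its singular points: if $X$ is K-unstable, then every optimal destabilizing center meets the singular locus. If $X$ is smooth and not a quadric, then it is K-stable. The proof extends an optimal degeneration of $X$ to the ambient space, and uses a volume inequality for unipotent foliations on K-semistable Fano varieties.
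\end{abstract}

\maketitle

\section{Introduction}

A Fano variety carries a K\"ahler-Einstein (KE) metric exactly when it is K-polystable \cite{CDS15, Tia15, LXZ22}. This condition is governed by the stability threshold $\delta(X)$ \cite{FO18, BJ20}. When $\delta(X)\leq 1$, the threshold is computed by a divisor over $X$ \cite{LXZ22}, whose center is called an \emph{optimal destabilizing center}. For an explicit Fano variety it is usually hard to say where such a center can lie.

Hypersurfaces and complete intersections are the basic test cases. For cubics, K-stability agrees with GIT stability. This was proved in dimension $3$ in \cite{LX19} and in dimension $4$ in \cite{Liu22} by estimating local volumes, and it is now known in every dimension; see \cite{OAI26} for the ODP Gap Conjecture, and the account in \cite{LXu26} of the work of Kong--Shen--Zhao--Zhao and Pan--Wu. Local volume estimates lose their force as the degree grows, and in higher degree K-stability differs from GIT stability. One still expects that instability is always caused by singularities. In particular, every smooth Fano complete intersection other than a linear space or a quadric should be K-stable (see \cite[Problem 6]{XZ26} and \cite[Conjectures 1.1 and 1.2]{CDG26}).

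In this paper we confirm this expectation when the index is small, with no restriction on the codimension. Throughout, $X\subset \bP^{n+c}$ is a complete intersection of dimension $n\geq 2$ and multidegree $2\leq d_1\leq\cdots\leq d_c$, where $c\geq 1$. Its \emph{index} is $r:=n+c+1-\sum_j d_j$, so that $\omega_X\cong\cO_X(-r)$. Logarithms are natural.

\begin{thm}\label{thm:main}
Let $X\subset\bP^{n+c}$ be a Fano complete intersection with klt singularities. Assume that
\begin{equation}\label{eq:small}
r\leq \max\Big\{d_1,\ \frac{n}{4\log n}\Big\}.
\end{equation}
\begin{enumerate}
\item If $X$ is K-unstable, then the center of every prime divisor over $X$ computing $\delta(X)$ meets $X_{\sing}$. Hence $X$ is K-semistable if and only if $\beta_X(E)\geq 0$ for every prime divisor $E$ over $X$ whose center meets $X_{\sing}$.
\item If $X$ is smooth and is not a quadric hypersurface, then $X$ is K-stable.
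\end{enumerate}
\end{thm}

Part (1) makes no assumption on the dimension of the singular locus, and none on the singularities beyond being klt. Condition \eqref{eq:small} holds for most multidegrees, which gives the following consequence.

\begin{cor}\label{cor:main}\leavevmode
\begin{enumerate}
\item The conclusions of Theorem \ref{thm:main} hold for all klt Fano complete intersections of index $1$ or $2$.
\item Among the multidegrees of $n$-dimensional Fano complete intersections, the proportion satisfying \eqref{eq:small} tends to $1$ as $n\to\infty$.
\end{enumerate}
For all multidegrees satisfying \eqref{eq:small}, every smooth member admits a KE metric.
\end{cor}

Earlier work has mostly concerned the smooth case. A general Fano complete intersection is K-polystable \cite{CDG26}, and so is every smooth intersection of two quadrics \cite{AGP06}. Smooth hypersurfaces of degree $d\geq 3$ are K-stable if $r=1$ \cite{Fuj19}, if $r=2$ \cite{AZ22}, or if $n\geq r^3$ \cite{AZ23}. By \cite{LXu26} they are also K-stable if $d\leq 4$ or $n\leq 2d$, which contains the case $c=1$ of Theorem \ref{thm:main}(2). In higher codimension, the closest results are for index $1$: the case $n\geq 10c$ \cite{Zhu20}, and hypersurfaces in quadrics \cite{Hu26}. We do not prove the conjecture of \cite{CDG26} in full. Our estimates give no conclusion when \eqref{eq:small} fails.

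We now describe the proof. Suppose that $E$ computes $\delta(X)\leq 1$ and that its center $Z$ lies in the smooth locus. The cone over $X$ degenerates along $E$ to a K-semistable cone pair. We extend this to a degeneration $Y$ of the ambient affine space, giving the equations of $X$ the smallest possible weights (Proposition \ref{prop:extension}). The constant vector fields that lower weights the most survive as commuting locally nilpotent derivations on $Y$. As in Matsushima's theorem, they are in tension with K-semistability. Let $\kappa$ be the rank of the foliation formed by those combinations of them which preserve the equations.

If $\kappa>0$, then K-semistability forces a certain twist of the canonical class of this foliation to have large volume (Theorem \ref{thm:volume}). On the other hand, $X$ is smooth along $Z$ with split normal bundle, and a Koszul complex shows that this canonical class is not big on any subvariety of dimension $\kappa+1$. The two estimates are incompatible when $r\leq n/(4\log n)$. If $\kappa=0$, then minimality of the weights produces a divisor on $Y$, and flowing its valuation along one of the derivations destabilizes $Y$. One borderline case remains when $\delta(X)=1$. For smooth $X$ we settle it by induction on the dimension.

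\section{K-stability of cones}

We work over $\bC$ and follow the conventions of \cite{KM98, Kol13}.

\subsection{Valuative criteria}

For a log Fano pair $(X,\Delta)$ and a prime divisor $E$ over $X$, we write $A_{X,\Delta}(E)$ for the log discrepancy. For an ample $\bQ$-divisor $L$ we put $S(L;E):=\vol(L)^{-1}\int_0^\infty\vol(L-tE)\,dt$. Set
\[
\beta_{X,\Delta}(E):=A_{X,\Delta}(E)-S(-K_X-\Delta;E),\qquad
\delta(X,\Delta):=\inf_E\frac{A_{X,\Delta}(E)}{S(-K_X-\Delta;E)}.
\]
The pair is K-semistable if and only if $\delta\geq 1$, and K-stable if and only if $\delta>1$; see \cite{LXZ22} and the references there.

\begin{thm}\label{thm:optimal}
Let $X$ be a klt Fano variety with $\delta:=\delta(X)\leq 1$.
\begin{enumerate}
\item \cite[Theorem 1.2]{LXZ22} The number $\delta$ is rational and is computed by a prime divisor over $X$.
\item \cite[Theorem 1.8]{LXZ22} There is an effective $D\sim_{\bQ}-K_X$ such that $(X,(1-\delta)D)$ is a K-semistable log Fano pair.
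\item \cite[Theorem 4.1]{BX19}, \cite[Lemma 3.1]{LWX21} If $(X,\Delta)$ is K-semistable and $\beta_{X,\Delta}(E)=0$, then $E$ induces a special test configuration whose central fiber is K-semistable.
\end{enumerate}
\end{thm}

It will be convenient to work on affine cones.

\begin{defn}
A \emph{cone pair} is a klt pair $(Y,\Delta)$ of the following form. We have $Y=\Spec Q$ for a finitely generated normal Gorenstein graded domain $Q=\bigoplus_{m\geq 0}Q_m$ of dimension $N\geq 2$, with $Q_0=\bC$ and $Q_1\neq 0$. The boundary is $\Delta=\sum_i b_i\dv(g_i)$ with $g_i\in Q$ homogeneous and $b_i\in\bQ_{>0}$.
\end{defn}

Fix a homogeneous generator $\omega$ of the canonical module of $Q$. By a \emph{homogeneous valuation} we mean a $\bG_m$-invariant valuation $\nu=t\cdot\ord_F$ of $\bC(Y)$, where $t\in\bQ_{\geq 0}$ and $F$ is a prime divisor on a normal variety birational to $Y$. We do not require $\nu$ to have a center on $Y$. Put
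\[
A_Y(\nu):=t(1+\ord_F\omega),\qquad A_{Y,\Delta}(\nu):=A_Y(\nu)-\sum_i b_i\nu(g_i),
\]
\[
w_m(\nu):=\max_{\{h_i\}}\sum_i\nu(h_i),\qquad
\Sigma(\nu):=\lim_{m\to\infty}\frac{N\, w_m(\nu)}{m\dim Q_m},
\]
where the maximum is over all bases of $Q_m$. The limit exists, and the same formula defines $\Sigma$ for any linearly bounded multiplicative filtration of $Q$ \cite{BC11}. The grading gives a homogeneous valuation $\deg$ with $\Sigma(\deg)=N$. We call
\[
\tau:=A_{Y,\Delta}(\deg)/N>0
\]
the \emph{slope} of $(Y,\Delta)$.

The quotient $\bar Y=\Proj Q$, together with the orbifold divisor and the image of $\Delta$, is a log Fano pair $(\bar Y,\bar\Delta)$. Here $Q$ is the section ring of an ample $\bQ$-divisor $L$, and $-K_{\bar Y}-\bar\Delta\sim_\bQ\tau N L$ (see \cite{Kol04}). Let $\bar\nu$ be the restriction of $\nu$ to $\bC(\bar Y)$, and let $\lambda(\nu)$ be the minimum of $\nu(h)/\deg h$ over nonconstant homogeneous $h\in Q$. Then
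\begin{equation}\label{eq:dictionary}
A_{Y,\Delta}(\nu)=A_{\bar Y,\bar\Delta}(\bar\nu)+\tau N\lambda(\nu),\qquad
\Sigma(\nu)=N\big(S(L;\bar\nu)+\lambda(\nu)\big).
\end{equation}
Hence $(\bar Y,\bar\Delta)$ is K-semistable if and only if
\begin{equation}\label{eq:Kss}
A_{Y,\Delta}(\nu)\geq\tau\,\Sigma(\nu)\quad\text{for every homogeneous valuation }\nu.
\end{equation}
In this case we call $(Y,\Delta)$ K-semistable. Inequality \eqref{eq:Kss} is unchanged if we add a rational multiple of $\deg$ to $\nu$.

\begin{lem}\label{lem:basis}
Let $(Y,\Delta)$ be a K-semistable cone pair of slope $\tau$, and let $\epsilon\in(0,1)\cap\bQ$. Let $m$ be sufficiently large and divisible, and let $\Phi_0$ be the product of the elements of any basis of $Q_m$. Then there are $p\geq 1$ and a homogeneous multiple $\Phi\neq 0$ of $\Phi_0^p$, with $\deg\Phi_0^p=(1-\epsilon)\deg\Phi$, such that $(Y,\Delta+\frac{\tau N}{\deg\Phi}\dv\Phi)$ is log canonical and
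\[
A_{Y,\Delta}(\nu)\geq\frac{\tau N}{\deg\Phi}\,\nu(\Phi)\quad\text{for every homogeneous valuation }\nu.
\]
\end{lem}

\begin{proof}
Let $\Gamma\sim_\bQ-K_{\bar Y}-\bar\Delta$ be the basis type divisor defined by $\Phi_0$. Since $\delta_m\to\delta\geq 1$ \cite{BJ20}, the pair $(\bar Y,\bar\Delta+(1-\epsilon)\Gamma)$ is klt. Add $\epsilon$ times a general member of $|-K_{\bar Y}-\bar\Delta|_\bQ$ to get a klt Calabi-Yau pair, and apply \eqref{eq:dictionary}.
\end{proof}

The next lemma is a version of the adjunction argument of \cite{AZ22}.

\begin{lem}\label{lem:adjunction}
Let $Y=\Spec Q$ for a finitely generated graded ring $Q$ with $Q_0=\bC$. Let $f\in Q_d$ be a nonzerodivisor, $Y':=V(f)$, and $\Delta=\sum b_i\dv(g_i)$ with $g_i$ homogeneous. Suppose that $(Y',\Delta|_{Y'})$ is a K-semistable cone pair of slope $\tau<d$. Then $(Y,\Delta+(1-\frac{\tau}{d})Y')$ is a K-semistable cone pair of slope $\tau$.
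\end{lem}

\begin{proof}
Normality and the Gorenstein property lift from $Y'$ to $Y$. The new pair is klt by inversion of adjunction, and it has slope $\tau$ by adjunction. It suffices to check \eqref{eq:Kss} for those $\nu$ which are nonnegative on $Q$.

Let $w'_m$ be the total weight in degree $m$ of the filtration induced by $\nu$ on $Q/(f)$, and let $\Sigma'$ be its $\Sigma$-invariant. Since $\nu$ is a valuation, we have $w_m=w_m'+w_{m-d}+\nu(f)\dim Q_{m-d}$. Summing this recursion gives
\begin{equation}\label{eq:cut}
\Sigma(\nu)=\Sigma'+\nu(f)/d.
\end{equation}
Apply Lemma \ref{lem:basis} on $Y'$ to a basis compatible with the induced filtration. Lift the basis to $Q$ without changing the weights, and lift the remaining factor of $\Phi$ to any homogeneous element. By inversion of adjunction \cite{Kaw07}, the lifted pair with $Y'$ added is log canonical near $Y'$, hence everywhere by homogeneity. Evaluating at $\nu$, and letting $m\to\infty$ and $\epsilon\to 0$, we get $A_{Y,\Delta}(\nu)-\nu(f)\geq\tau\Sigma'$. By \eqref{eq:cut} this is the required inequality.
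\end{proof}

\subsection{Derivations of degree $-1$}

A derivation of degree $-1$ of $Q$ is locally nilpotent. We use two standard facts about such derivations. First, let $\eta_1,\dots,\eta_\rho$ be commuting locally nilpotent derivations of a finitely generated domain, linearly independent over its fraction field. After inverting one invariant element, the ring becomes a polynomial ring in variables $y_1,\dots,y_\rho$ over its invariants, with $\eta_i=\partial/\partial y_i$. Second, a locally nilpotent derivation of $Q$ preserves $\omega$, because all units of $Q$ are constant.

A \emph{linear slice} of a derivation $\eta$ of degree $-1$ is an element $y\in Q_1$ with $\eta y=1$. If $\eta$ has no linear slice, then $\eta^mQ_m=0$ for all $m\geq 1$. Applying this to a finite set of generators, we find $\sigma<1$ such that
\begin{equation}\label{eq:sigma}
\eta^jQ_m=0\quad\text{whenever } j>\sigma m.
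\end{equation}
For every $\eta$, condition \eqref{eq:sigma} holds with $\sigma=1$.

\begin{lem}\label{lem:count}
Let $Q$ be a graded vector space with $\dim Q_m=\binom{m+N-1}{N-1}$. Let $\eta_1,\dots,\eta_\rho$ be commuting operators of degree $-1$, and assume that $\eta_1$ satisfies \eqref{eq:sigma} for some $\sigma\in[0,1]$. Put $\deg_\eta h:=\max\{|\alpha|:\eta^\alpha h\neq 0\}$. Then $Q_m$ has a basis $\{h_l\}$ with
\[
\sum_l\deg_\eta h_l\leq\big(\rho-(1-\sigma)^N+o(1)\big)\frac{m\dim Q_m}{N},
\]
where the error term depends only on $m$, $N$, $\rho$ and $\sigma$.
\end{lem}

\begin{proof}
Let $\alpha(h)$ be the largest $\alpha$ in the graded lexicographic order with $\eta^\alpha h\neq 0$. Choose a basis compatible with the resulting filtration of $Q_m$. The operator $\eta_i^j$ is injective on the span of those $h_l$ with $\alpha_i(h_l)\geq j$, so there are at most $\dim Q_{m-j}$ of them. For $i=1$ and $j>\sigma m$ there are none. Now sum over $i$ and over $j\geq 1$.
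\end{proof}

\begin{lem}\label{lem:flow}
Let $(Y,\Delta)$ be a K-semistable cone pair with $\dim Q_m=\binom{m+N-1}{N-1}$. Let $\eta\neq 0$ be a derivation of degree $-1$, let $0\neq x\in Q_1$ satisfy $\eta x=0$, and let $G$ be a prime component of $\dv(x)$. Let $e\geq 0$ be the vanishing order of the vector field $\eta$ along $G$. Assume that
\[
\eta^2g_i=0\quad\text{and}\quad\ord_G(\eta g_i)>e\qquad\text{for all } i.
\]
Then $\eta$ has a linear slice, and $\ord_G g_i=0$ whenever $\eta g_i=0$.
\end{lem}

\begin{proof}
Let $\pi$ be a local equation of $G$. The vector field $\eta/\pi^e$ kills $x$, so it is tangent to $G$. Hence $\ord_G(\eta h)\geq\ord_Gh+e$ for all $h\in Q$. Moreover, there is $h_N\in Q$ with $\ord_Gh_N=0$ and $\ord_G(\eta h_N)=e$. For $s\geq e$ define
\[
\nu_s(h):=\min_{i\geq 0}\big(\ord_G(\eta^ih)-si\big).
\]
This is a $\bG_m$-invariant valuation, being the pullback of a Gauss valuation under the homomorphism $\exp(u\eta)\colon Q\to Q[u]$. We have $\nu_e=\ord_G$ and $\nu_s(\eta h)\geq\nu_s(h)+s$. So $\eta$ induces a derivation $\eta_s$ of $\gr_{\nu_s}Q$ of weight $s$. We will test \eqref{eq:Kss} on $\nu:=\nu_{e+1}$.

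First we show that $A_Y(\nu)\leq 0$. On $K:=\Frac(\ker\eta)$ the valuations $\nu$ and $\ord_G$ agree. The restriction of $\ord_G$ to $K$ is an Abhyankar valuation, so there are $h_1,\dots,h_{N-1}\in K$ with algebraically independent initial forms. Since $\eta$ preserves $\omega$, there is $\phi\in K$ with
\[
\omega=\frac{\phi\, h_N}{\eta h_N}\;d\log h_1\wedge\cdots\wedge d\log h_N.
\]
The logarithmic form on the right has at most a simple pole along any divisor. It has a pole exactly when the initial forms of $h_1,\dots,h_N$ are algebraically independent. For the divisor $G$ this gives $1\geq\ord_G\phi-e$. For $\nu$, the minimum defining $\nu(h_N)$ is attained at some $i\geq 1$, so $\nu(\eta h_N)=\nu(h_N)+e+1$. Thus $\eta_{e+1}$ kills the initial forms of $h_1,\dots,h_{N-1}$ but not that of $h_N$, and the $N$ initial forms are algebraically independent. Therefore $\nu$ is divisorial, and $A_Y(\nu)=\ord_G\phi-e-1\leq 0$.

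Next we estimate $\Sigma(\nu)$. Let $\sigma\in[0,1]$ satisfy \eqref{eq:sigma}. For $h\in Q_m$ with initial form $\bar h\in\gr_{\nu_s}Q$, and for small $\epsilon>0$, we have
\[
\nu_{s+\epsilon}(h)=\nu_s(h)-\epsilon\deg_{\eta_s}\bar h.
\]
Apply Lemma \ref{lem:count} to $\eta_s$ and lift the resulting basis to $Q_m$. We find that the lower right derivative of the Lipschitz function $s\mapsto w_m(\nu_s)$ is at least $-(1-(1-\sigma)^N+o(1))\frac{m\dim Q_m}{N}$, uniformly in $s$. Also $\Sigma(\ord_G)\geq 1$, because $\ord_G\geq j$ on $x^jQ_{m-j}$. Integrating over $[e,e+1]$ gives $\Sigma(\nu)\geq(1-\sigma)^N$.

Now \eqref{eq:Kss} yields $-\sum_ib_i\nu(g_i)\geq\tau(1-\sigma)^N$. By assumption $\nu(g_i)\geq 0$ for all $i$, and $\nu(g_i)=\ord_Gg_i$ when $\eta g_i=0$. Hence $\sigma=1$ and all $\nu(g_i)$ vanish, which proves both statements.
\end{proof}

\section{Degenerating the ambient space}\label{sec:ambient}

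From now on, $X\subset\bP^{n+c}$ is a klt Fano complete intersection with $\delta:=\delta(X)\leq 1$. We fix a prime divisor $E$ over $X$ computing $\delta$, and we assume that \emph{its center $Z$ is contained in the smooth locus of $X$}. Put
\[
N:=n+c+1,\qquad k:=\sum_j(d_j-1)=n+1-r,\qquad\tau:=\frac{\delta r}{n+1}<1.
\]
Let $P$ be the polynomial ring in $N$ variables and let $R$ be the homogeneous coordinate ring of $X$. We regard $E$ as a homogeneous valuation on $\Spec R$ with $\lambda(E)=0$. Then
\begin{equation}\label{eq:E}
A_X(E)=\tau\,\Sigma(E).
\end{equation}

Write the divisor $(1-\delta)D$ of Theorem \ref{thm:optimal}(2) as $b\dv(g)$, where $g\in R$ is homogeneous of positive degree and $b\geq 0$. Then $b>0$ if and only if $\delta<1$. When $\delta=1$ we omit this term everywhere. K-semistability of the pair forces $E(g)=0$ and $\beta_{X,b\dv(g)}(E)=0$. So Theorem \ref{thm:optimal}(3) gives a special test configuration. The relative cone over it, with respect to the closure of the hyperplane class, is
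\[
\cC:=\Spec\bigoplus_{i\in\bZ}u^{-i}\{h\in R: E(h)\geq i\}\longrightarrow\bA^1_u.
\]
Its central fiber is $\Spec R^\circ$ with $R^\circ:=\gr_ER$. As in the proof of \cite[Theorem 3.1]{Liu22}, this is the cone over the central fiber of the test configuration. The canonical module of $\cC$ is generated by $u^{-A_X(E)}\omega_R\wedge du$, where $\omega_R$ generates that of $R$. Thus $(\Spec R^\circ,b\dv(\bar g))$ is a K-semistable cone pair of slope $\tau$. Here and below a bar on an element denotes its initial form.

The ring $R^\circ$ is bigraded by degree and weight, and its weight zero part is the homogeneous coordinate ring of $Z$. Fix nonzero bihomogeneous generators $\bar z_\alpha$ of $R^\circ$ of positive degree, and finitely many bihomogeneous generators $\Psi_i\in\bC[Z_\alpha]$ of the ideal of their relations. Fix a rational number $\epsilon_0$ with
\[
0<\epsilon_0<\max_\alpha\ \wt(\bar z_\alpha)/\deg(\bar z_\alpha).
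\]

\begin{defn}
Consider triples $(z,f,t)$, where the $z_\alpha\in P$ are homogeneous with initial forms $\bar z_\alpha$ in $R^\circ$, the $f_j\in P_{d_j}$ generate the ideal of $X$, and the $t_j\geq\epsilon_0$ are rational. In $\bC[Z_\alpha,S_j]$ give $Z_\alpha$ the bidegree of $\bar z_\alpha$, and give $S_j$ degree $d_j$ and weight $t_j$. We call the triple \emph{admissible} if for every $i$ there is a polynomial $\Psi_i'$, homogeneous of the same degree as $\Psi_i$, such that
\begin{itemize}
\item $(\Psi_i+\Psi_i')(z,f)=0$ in $P$;
\item every monomial of $\Psi_i'$ has weight at least $\wt\Psi_i$, with strict inequality if it involves no $S_j$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:extension}
There is an admissible triple minimizing $\sum_jt_j$. For any such triple, let $v$ be the filtration of $P$ induced by the weights through the surjection $\bC[Z_\alpha,S_j]\to P$. Put $Q:=\gr_vP$ and $Y:=\Spec Q$.
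\begin{enumerate}
\item The filtration $v$ is a valuation with $v(f_j)=t_j$. The elements $\bar f_1,\dots,\bar f_c$ form a regular sequence in $Q$, with quotient $R^\circ$.
\item With $\Delta:=b\dv(\bar g)+\sum_j(1-\frac{\tau}{d_j})\dv(\bar f_j)$, the pair $(Y,\Delta)$ is a K-semistable cone pair of slope $\tau$.
\item We have $\Sigma(E)-A_X(E)\leq\sum_j(1-\frac1{d_j})t_j$.
\item If $t_l>\epsilon_0$, then $Q$ has no derivation $\partial$ with $\partial\bar f_l=1$ and $\partial\bar f_j=0$ for all $j\neq l$.
\end{enumerate}
\end{prop}

Since all $t_j$ are positive, $Q$ and $R^\circ$ have the same weight zero part. We denote it by $Q^0$. In (2) we regard $\bar g$ as an element of $Q^0$.

\begin{proof}
Choose any $z$ and $f$. In $R$, the element $\Psi_i(z)$ is a combination of monomials in $z$ of larger weight. So $(z,f,t)$ is admissible when all $t_j$ are large. Once the $\Psi'_i$ are given, the conditions on $t$ define a closed rational polyhedron, which depends only on the monomials occurring in the $\Psi_i'$. The degrees are fixed, so only finitely many polyhedra occur. Hence the minimum of $\sum t_j$ is attained.

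(1) Let $s_j\in Q$ be the image of $S_j$. By admissibility, $Q/(s_1,\dots,s_c)$ is a quotient of $R^\circ$. Comparing Hilbert series coefficientwise, we get
\[
\frac1{(1-q)^N}=H_Q(q)\leq\frac{H_{Q/(s)}(q)}{\prod_j(1-q^{d_j})}\leq\frac{H_R(q)}{\prod_j(1-q^{d_j})}=\frac1{(1-q)^N}.
\]
So the $s_j$ form a regular sequence and $Q/(s)=R^\circ$. It follows that $Q$ is a domain, that $v$ is a valuation, and that $s_j=\bar f_j$.

(2) Apply Lemma \ref{lem:adjunction} $c$ times.

(3) The valuation $v$ is divisorial because $\dim Q=N$. By \eqref{eq:cut} we have $\Sigma(v)=\Sigma(E)+\sum t_j/d_j$. After a base change clearing denominators, $\cC$ is cut out in the degeneration of $\bA^N$ along $v$ by the functions $u^{-t_j}f_j$. Adjunction then gives $A_{\bA^N}(v)=A_X(E)+\sum t_j$. Finally, $A_{\bA^N}(v)\geq\Sigma(v)$ because $\bP^{N-1}$ is K-semistable.

(4) Suppose that $\partial$ exists. We may assume that it is bihomogeneous. It then has negative degree, so it is locally nilpotent, and $Q=Q'[\bar f_l]$ with $Q':=\ker\partial$. By subtracting from each $z_\alpha$ a multiple of $f_l$ of the same degree and weight, we may arrange that its initial form in $Q$ lies in $Q'$. The initial forms of the new $z_\alpha$ and of the $f_j$ still generate $Q$, so these elements induce the same filtration $v$.

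Now $Q'/(\bar f_j)_{j\neq l}=R^\circ$. Hence each $\Psi_i$ lifts to a bihomogeneous relation of $Q$ which does not involve $S_l$. Evaluated in $P$, this relation is a combination of monomials of strictly larger weight. We obtain polynomials $\Psi_i'$ in which every monomial involving $S_l$ has weight greater than $\wt\Psi_i$. So $t_l$ can be decreased, contrary to minimality.
\end{proof}

We fix such a minimal triple. Let $\mu$ be the smallest number such that $v(\partial h)\geq v(h)-\mu$ for all $h\in P$ and all constant vector fields $\partial$ on $\bA^N$. It exists, and equality is attained, because the inequality can be tested on the $z_\alpha$ and $f_j$. Each $\partial$ induces a derivation $\bar\partial$ of $Q$ of degree $-1$ and weight $-\mu$. These derivations form a nonzero vector space $W$. They commute, and they kill $Q^0$.

Every nonzero $h\in P_m$ has a nonzero derivative of order $m$, so $v(h)\leq m\mu$. Hence $\mu>\epsilon_0$. Since $df_j$ does not vanish along $Z$, we also have $\mu\geq t_j$. Put $J:=\{j: t_j=\mu\}$. Then
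\begin{equation}\label{eq:action}
\bar\partial\bar f_j=(\partial f_j)|_Z\in Q^0_{d_j-1}\quad(j\in J),\qquad\bar\partial\bar f_j=0\quad(j\notin J).
\end{equation}
Because $X$ is smooth along $Z$, the resulting map
\begin{equation}\label{eq:surj}
W\otimes\cO_Z\longrightarrow\bigoplus_{j\in J}\cO_Z(d_j-1)
\end{equation}
is surjective at every point of $Z$. Let $\rho\geq 1$ be the dimension of the span of $W$ over $\bC(Y)$, and define
\[
\kappa:=\rho-|J|\geq 0.
\]
We write $\fn\subset Q$ for the ideal generated by $Q^0_1$. We say that $W$ is \emph{free} if every nonzero $\eta\in W$ has a linear slice.

\begin{lem}\label{lem:free}
If $W$ is free and $J=\{1,\dots,c\}$, then $X$ is a quadric hypersurface.
\end{lem}

\begin{proof}
Choose $y_i\in Q_1$ dual to a basis $\eta_i$ of $W$. Then $\dim W=\rho$, and $Q=Q'[y_1,\dots,y_\rho]$ where $Q'$ is the ring of invariants. The ring $Q'$ is klt and contains $Q^0$. By \eqref{eq:surj}, the maximal minors of the $c\times\rho$ matrix $(\eta_i\bar f_j)$ vanish only at the vertex of $\Spec Q^0$. The height bound for determinantal ideals gives $\dim Q^0\leq\rho-c+1$.

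Let $a\leq\dim Q^0$ be the height of $\fn':=Q^0_1Q'$. Then $\lct(\fn')\leq a$, so there is a homogeneous valuation $\nu\geq 0$ on $Q'$ with $\nu(\fn')=1$ and log discrepancy at most $a$. Put $\theta:=d_1-1$, and extend $\nu$ monomially to $Q$ by $\nu(y_i)=-\theta$. By \eqref{eq:action} we have $\nu(\bar f_j)\geq 0$. Hence $A_{Y,\Delta}(\nu)\leq a-\theta\rho$.

The ideal $\fn'$ contains a regular sequence $x_1,\dots,x_a$ of linear forms. So $Q$ is a free module over $\bC[x_1,\dots,x_a,y_1,\dots,y_\rho]$ with a homogeneous basis contained in $Q'$. In the associated monomial basis of $Q_m$, each $x_i$ and each $y_i$ has average exponent $m/N$. Therefore $\Sigma(\nu)\geq a-\theta\rho$. Since $\tau<1$, inequality \eqref{eq:Kss} gives $\theta\rho\leq a\leq\rho-c+1$. Thus $c=1$ and $d_1=2$.
\end{proof}

\begin{prop}\label{prop:rank}
We have $\kappa\leq r/d_1$. If equality holds, then $\delta=1$ and $X$ is a quadric hypersurface.
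\end{prop}

\begin{proof}
Choose $\eta_1,\dots,\eta_\rho\in W$ linearly independent over $\bC(Y)$. Here $\eta_1$ can be any nonzero element of $W$. Write $Q\subset K[y_1,\dots,y_\rho]$, where $K$ is the field of invariants and $\eta_i=\partial/\partial y_i$. Then $\nu:=-\deg_\eta$ is the valuation of the hyperplane at infinity of $\bA^\rho_K$. It is homogeneous, and $A_Y(\nu)=-\rho$ since $\omega$ is invariant. We have $\nu(\bar f_j)=-1$ for $j\in J$, and $\nu$ vanishes on the other equations of $\Delta$. By Lemma \ref{lem:count}, $\Sigma(\nu)\geq-\rho$, and the inequality is strict if $\eta_1$ has no linear slice. So \eqref{eq:Kss} gives $-\rho+\sum_{j\in J}(1-\frac\tau{d_j})\geq-\tau\rho$. Equivalently,
\[
\kappa\leq\frac{\tau}{1-\tau}\sum_{j\in J}\frac{d_j-1}{d_j}\leq\frac rk\cdot\frac k{d_1}.
\]
If equality holds throughout, then $W$ is free, $\delta=1$ and $J=\{1,\dots,c\}$. We conclude by Lemma \ref{lem:free}.
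\end{proof}

\section{Volume estimates for the tangent foliation}

In this section we show that $\kappa=0$ under condition \eqref{eq:small}.

\subsection{Two lemmas on volumes}

The first lemma rests on a Koszul complex argument of the kind used for forms on complete intersections.

\begin{lem}\label{lem:koszul}
Let $T$ be a smooth projective variety of dimension $\ell\geq\kappa\geq 1$. Let $\cM$ be the kernel of a surjection from a trivial bundle $W\otimes\cO_T$ onto a direct sum $\cN$ of nef line bundles. Let $\cL$ be a line subbundle of $\bigwedge^\kappa\cM^*$.
\begin{enumerate}
\item If $\ell>\kappa$, then $\cL$ is not big.
\item Let $L$ be a semiample and big $\bQ$-divisor, and let $k\geq 0$ be such that $kL-\cL$ is $\bQ$-effective. Then for all rational $s,t\geq 0$,
\[
\vol(sL+t\cL)\leq\binom\ell\kappa s^{\ell-\kappa}(s+kt)^\kappa\,(L^\ell).
\]
\end{enumerate}
\end{lem}

\begin{proof}
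(1) Suppose that $p\cL\sim A+D$ with $A$ ample and $D$ effective. After a log resolution and a Kawamata cover, we may assume that $D=pD'$ for an effective Cartier divisor $D'$, and that $A$ is nef and big. Then $\cA:=\cL(-D')$ is a nef and big subsheaf of $\bigwedge^\kappa\cM^*$. The Koszul complex resolves $\bigwedge^\kappa\cM^*\otimes\cA^{-1}$ by the bundles
\[
\Sym^i\cN^*\otimes\textstyle\bigwedge^{\kappa-i}W^*\otimes\cA^{-1},\qquad 0\leq i\leq\kappa.
\]
The $i$-th bundle has $H^i=0$ by Kawamata-Viehweg vanishing, since $i<\ell$. Hence $H^0(\bigwedge^\kappa\cM^*\otimes\cA^{-1})=0$, a contradiction.

(2) We use induction on $\ell$. The case $\ell=\kappa$ follows from the effectivity of $kL-\cL$. For $\ell>\kappa$, let $T'$ be a general member of a base point free system $|eL|$. It satisfies the same hypotheses as $T$. Filter sections by their order of vanishing along $T'$, and use that $\vol(t\cL)=0$ by (1). This gives
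\[
\vol(sL+t\cL)\leq\frac\ell e\int_0^s\vol_{T'}(uL+t\cL)\,du
\leq\ell\binom{\ell-1}\kappa\frac{s^{\ell-\kappa}}{\ell-\kappa}(s+kt)^\kappa(L^\ell),
\]
which is the claim.
\end{proof}

The second lemma is a packing statement in the spirit of the asymptotic Nagata bound of \cite{Kuc96}, for points that come in fibers of a finite map.

\begin{lem}\label{lem:packing}
Let $T$ be a smooth projective variety of dimension $\ell\geq 1$, and let $\pi\colon T^\circ\to B$ be a finite \'etale morphism of degree $q$ from a dense open subset of $T$. Let $\cD$ be a $\bQ$-divisor on $T$ and let $v_1>\vol(\cD)$. Then there are a nonempty finite set $\Pi\subset B$ and $s\in\bQ_{>0}$ with $q|\Pi|s^\ell<v_1$, such that no effective $\bQ$-divisor $\Gamma\sim_\bQ\cD$ has multiplicity at least $s$ at every point of $\pi^{-1}(\Pi)$.
\end{lem}

\begin{proof}
After adding an ample divisor to $\cD$ we may assume that $0<\vol(\cD)<v_1$. Choose a rational $\epsilon\in(0,1)$ with $\vol(\cD)<(1-\epsilon)^\ell v_1$, and put $v_0:=\epsilon^\ell\vol(\cD)$.

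Consider ample $\bQ$-divisors $A$ on smooth birational models of $T$ such that $\cD-A$ is $\bQ$-effective and $(A^\ell)\geq v_0/2$. We claim that their Seshadri constants at very general points have a common lower bound $s_0>0$. Indeed, by \cite{AI20} the volume of $A$ is at most $\ell!$ times the product of its $\ell$ successive minima. The smallest of these is the Seshadri constant. The largest is the supremum of the multiplicities of members of $|A|_\bQ$ at a very general point, and this is bounded in terms of $\cD$.

Fix a rational $0<s_1\leq s_0/q$. For a finite set $\Pi$, let $\cD_\Pi:=\cD-s_1\sum_{y\in\pi^{-1}(\Pi)}E_y$ on the blow-up of $\pi^{-1}(\Pi)$. Suppose that $\vol(\cD_\Pi)\geq v_0$. Take a Fujita approximation $A$ of $\cD_\Pi$ with $(A^\ell)\geq v_0/2$, and a very general point $p\in B$. Each of the $q$ divisors $A-qs_1E_y$ with $y\in\pi^{-1}(p)$ is nef, hence so is their average. Therefore vanishing to order $ms_1$ along $\pi^{-1}(p)$ imposes $q(ms_1)^\ell/\ell!+o(m^\ell)$ independent conditions on $H^0(mA)\subset H^0(m\cD_\Pi)$. Thus
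\[
\vol(\cD_{\Pi\cup\{p\}})\leq\vol(\cD_\Pi)-qs_1^\ell.
\]
Starting from the empty set, after finitely many steps we reach $\Pi$ with $\vol(\cD_\Pi)<v_0$ and $q|\Pi|s_1^\ell\leq\vol(\cD)$. Put $s:=s_1/(1-\epsilon)$. If $\Gamma$ as in the statement existed, then $\cD_\Pi-\epsilon\cD$ would be $\bQ$-effective. This would give $\vol(\cD_\Pi)\geq v_0$, a contradiction.
\end{proof}

\subsection{The lower bound from K-semistability}

We return to the setting of Section \ref{sec:ambient} and assume that $\kappa\geq 1$. Put $\ell:=N-1-\kappa$. By Proposition \ref{prop:rank} we have $\ell>\kappa$. Fix $0\neq x\in Q^0_1$, and let $L$ be the $\bQ$-divisor on $\bar Y=\Proj Q$ defined by $x$. The vector fields $x\eta$ with $\eta\in W$ have degree zero. They define an action of the additive group $W$ on $\{x\neq 0\}\subset\bar Y$, whose general orbit has dimension $\rho$.

Choose sections $\xi_1,\dots,\xi_\kappa$ of the kernel of \eqref{eq:surj} over $Z\cap\{x\neq 0\}$ which give generically independent vector fields on $\bar Y$. These vector fields commute and are locally nilpotent. So there is an open subset
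\[
B\times\bA^\kappa\subset\{x\neq0\}\subset\bar Y,\qquad \xi_i=\partial/\partial y_i,
\]
with $B$ smooth of dimension $\ell$. We call the fibers over $B$ \emph{leaves}. The form $\omega$ and all the equations of $\Delta$ are invariant under the $\xi_i$. We shrink $B$ so that the closures of the leaves admit a simultaneous resolution over $B$. Let $\Lambda$ be their common degree with respect to $L$.

Let $V\subset\bar Y$ be the intersection of $\kappa$ general members of a very ample system $|eL|$. Choose a resolution $T\to V$ with the following two properties. The rational map $T\dashrightarrow Z$ given by $Q^0\subset Q$ is a morphism, and the stabilizers in $W$ of general points of $T$ extend to a subbundle $\cS\subset W\otimes\cO_T$. After shrinking $B$ again, $T^\circ:=V\cap(B\times\bA^\kappa)$ is an open subset of $T$ on which $\cS$ is the bundle of stabilizers, and $\pi\colon T^\circ\to B$ is finite \'etale. We have
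\begin{equation}\label{eq:degrees}
\deg\pi=e^\kappa\Lambda,\qquad(L^\ell\cdot T)=e^\kappa,
\end{equation}
since $(L^{N-1})=1$. Let $\cM$ be the pullback to $T$ of the kernel of \eqref{eq:surj}. Then $\cS\subset\cM$, and
\[
\cK:=\cM/\cS
\]
is a vector bundle of rank $\kappa$, framed by the $\xi_i$ over $T^\circ$. Put $\cL:=\det\cK^*$.

\begin{thm}\label{thm:volume}
Let $t:=1/(\tau N)$ and $\cD:=(1-\kappa t)L+t\cL$ on $T$. Then
\[
\binom{N-1}\kappa\frac{\vol(\cD)}{(L^\ell\cdot T)}\geq\exp(-1).
\]
\end{thm}

The count in Step 1 below is the usual one for subvarieties with trivial normal bundle, as in \cite[Proposition 3.1]{LM25}.

\begin{proof}
Assume that the inequality fails. By Lemma \ref{lem:packing} and \eqref{eq:degrees}, there are $\Pi\subset B$ and $s>0$ with
\[
\Theta:=\binom{N-1}\kappa|\Pi|s^\ell\Lambda<\exp(-1),
\]
such that no effective $\Gamma\sim_\bQ\cD$ has multiplicity at least $s$ along $\pi^{-1}(\Pi)$. We will construct such a $\Gamma$.

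\emph{Step 1: a divisor vanishing along many leaves.} For $h\in Q_m$, let $o(h)$ be the minimum of the vanishing orders of $h$ along the leaves over $\Pi$. On the simultaneous resolution the leaves have trivial normal bundle. So for $u>0$ and divisible $m$, the condition $o(h)\geq usm$ has codimension at most
\[
|\Pi|\,\frac{(usm)^\ell}{\ell!}\cdot\frac{\Lambda m^\kappa}{\kappa!}+O(m^{N-2})=\big(\Theta u^\ell+O(1/m)\big)\dim Q_m.
\]
Take a basis of $Q_m$ compatible with $o$. As $m\to\infty$, the lower limit of the average of $o/(sm)$ over this basis is at least
\[
\int_0^{\Theta^{-1/\ell}}(1-\Theta u^\ell)\,du=\frac\ell{\ell+1}\Theta^{-1/\ell}>1.
\]
Hence Lemma \ref{lem:basis}, with $\epsilon$ small, gives a homogeneous $\Phi\in Q$ of some degree $m'$ such that
\begin{equation}\label{eq:Phi}
o(\Phi)\geq sm',\qquad\nu(\Phi)\leq tm'A_{Y,\Delta}(\nu)\quad\text{for all homogeneous }\nu.
\end{equation}

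\emph{Step 2: Taylor expansion along the leaves.} Consider
\[
\widehat\Phi(\eta):=\sum_{j\geq0}\frac1{j!}\,\frac{\eta^j\Phi}{x^{m'-j}}\Big|_T .
\]
This is a polynomial function on $W$ with coefficients in $\bC(T)$. At a point $y\in T^\circ$ it is the pullback of $\Phi/x^{m'}$ under the orbit map of $y$. So it is invariant under translation by $\cS$, and its restriction to $\cM$ descends to $\cK$. We denote the result again by $\widehat\Phi=\sum_j\widehat\Phi_j$. Since $\eta^j\Phi\in Q_{m'-j}$, the term $\widehat\Phi_j$ is a rational section of $\Sym^j\cK^*$ with poles bounded by $(m'-j)L$. In the frame $\xi_i$, the polynomial $\widehat\Phi$ is the Taylor expansion of $\Phi/x^{m'}$ in $y_1,\dots,y_\kappa$. By \eqref{eq:Phi}, all its coefficients vanish to order at least $sm'$ at each point of $\pi^{-1}(\Pi)$.

\emph{Step 3: semistability.} Choose any linear coordinates on the generic fiber of $\cK$, and integer weights $\lambda_1,\dots,\lambda_\kappa$. Let $\nu_\lambda$ be the corresponding monomial valuation of $\bC(T)(y_1,\dots,y_\kappa)$, trivial on $\bC(T)$. This field is a finite extension of $\bC(\bar Y)$. Take the Gauss extension with $\nu_\lambda(x)=0$ and restrict it to $\bC(Y)$. We get a homogeneous valuation $\nu$.

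Since $\omega$ is invariant under the $\xi_i$, its logarithmic order along $\nu_\lambda$ is $\sum\lambda_i$. Logarithmic orders of top forms are preserved under finite field extensions, so $A_Y(\nu)=\sum\lambda_i$. Also, $\nu$ vanishes on the equations of $\Delta$. So \eqref{eq:Phi} gives
\[
\nu_\lambda(\widehat\Phi)\leq tm'\sum_i\lambda_i.
\]
Choose $p\geq 1$ such that $w:=tpm'$ is an integer. The last inequality says that no one-parameter subgroup of $\mathrm{GL}_\kappa$ defined over $\bC(T)$ drives the vector
\[
\widehat\Phi^{\otimes p}\otimes(\xi_1\wedge\cdots\wedge\xi_\kappa)^{\otimes w}
\]
to zero. By Kempf's form of the Hilbert-Mumford criterion over a perfect field \cite{Kem78}, this vector is semistable. After replacing $p$ and $w$ by a common multiple, we obtain a $\mathrm{GL}_\kappa$-equivariant polynomial map
\[
I\colon\bigoplus_{j\leq m'}\Sym^j(\bC^\kappa)^*\longrightarrow\big(\textstyle\bigwedge^\kappa(\bC^\kappa)^*\big)^{\otimes w},
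\]
homogeneous of degree $p$, with $I(\widehat\Phi)\neq 0$.

\emph{Step 4: conclusion.} By equivariance, $I(\widehat\Phi)$ is a rational section of $\cL^{\otimes w}$. Equivariance under scalars shows that each monomial of $I$ is a product of $p$ coefficients whose orders $j$ add up to $\kappa w$. So the poles of $I(\widehat\Phi)$ are bounded by $(pm'-\kappa w)L$. It vanishes to order at least $psm'$ at each point of $\pi^{-1}(\Pi)$, and these points lie outside the support of $L$. Therefore
\[
\Gamma:=\frac1{pm'}\Big(\dv I(\widehat\Phi)+(pm'-\kappa w)L\Big)\sim_\bQ\cD
\]
is effective, with multiplicity at least $s$ along $\pi^{-1}(\Pi)$. This is the desired contradiction.
\end{proof}

\begin{prop}\label{prop:kappa0}
Assume \eqref{eq:small}. Then $\kappa=0$, unless $\delta=1$ and $X$ is a quadric hypersurface.
\end{prop}

\begin{proof}
If $r\leq d_1$, this follows from Proposition \ref{prop:rank}. So assume that $3\leq r\leq n/(4\log n)$. This forces $n\geq 46$. Suppose that $\kappa\geq 1$.

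Let $H$ be the pullback of $\cO_Z(1)$ to $T$. The difference $L-H$ is represented by the fixed part of the linear system $Q^0_1$, so it is $\bQ$-effective. We have
\[
\cL\sim\sum_{j\in J}(d_j-1)H-\det(W\otimes\cO_T/\cS),
\]
and the last line bundle is globally generated. So $kL-\cL$ is $\bQ$-effective. Moreover, $\cL$ is a subbundle of $\bigwedge^\kappa\cM^*$. Thus Lemma \ref{lem:koszul} applies. By Theorem \ref{thm:volume} the divisor $\cD$ is big, so $\kappa t<1$, and
\[
\exp(-1)\leq\binom{N-1}\kappa\binom\ell\kappa(1-\kappa t)^{\ell-\kappa}(1+kt)^\kappa.
\]
Put $a:=Nt=1/\tau$. Taking logarithms and dividing by $\kappa$, we get
\[
a\Big(1-\frac{2\kappa+1}N\Big)\leq 1+2\log N+\log(1+a).
\]
By Proposition \ref{prop:rank} we have $2\kappa+1\leq r+1\leq\frac43r$, so $\frac{2\kappa+1}N\leq\frac1{3\log n}<0.1$. Also $N\leq n+1+k\leq 2n$, and $a\geq\frac{n+1}r>4\log n$. The function $0.9a-\log(1+a)$ is increasing for $a\geq 1$. It follows that
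\[
1.6\log n-\log(1+4\log n)\leq 1+2\log 2<2.4.
\]
The left side is increasing for $n\geq 46$ and exceeds $3$ at $n=46$. This is a contradiction.
\end{proof}

\section{The transversal case}

It remains to treat the case $\kappa=0$, in which the orbits of $W$ are generically transversal to the fibers of $(\bar f_1,\dots,\bar f_c)$. Then $J\neq\emptyset$. By \eqref{eq:action} and \eqref{eq:surj}, the span of $W$ over $\bC(Y)$ has a basis $(\partial_l)_{l\in J}$ with $\partial_l\bar f_l=1$ and $\partial_l\bar f_j=0$ for all $j\neq l$. Every $\eta\in W$ satisfies
\begin{equation}\label{eq:expand}
\eta=\sum_{l\in J}(\eta\bar f_l)\,\partial_l.
\end{equation}

\begin{prop}\label{prop:transversal}
If $\kappa=0$, then $\delta=1$ and some $\eta\in W$ has a linear slice.
\end{prop}

\begin{proof}
By \eqref{eq:surj}, each $\partial_l$ is regular on $Y\setminus V(\fn)$. Choose $l\in J$ with $d_l$ minimal. Since $t_l=\mu>\epsilon_0$, Proposition \ref{prop:extension}(4) says that $\partial_l$ is not regular on $Y$. As $Y$ is normal, $\partial_l$ has a pole along a prime divisor $G\subset V(\fn)$.

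Choose $x\in Q^0_1$ with $p:=\ord_Gx\geq1$ minimal. The functions $\eta\bar f_j/x^{d_j-1}$ lie in $\cO_{Y,G}$. By \eqref{eq:surj} they define a surjection $W\otimes\cO_{Y,G}\to\cO_{Y,G}^{J}$. Hence $x^{d_l-1}\partial_l$ is an $\cO_{Y,G}$-linear combination of elements of $W$. So some $\eta\in W$ vanishes along $G$ to an order $e<p(d_l-1)$. On the other hand, $\ord_G(\eta\bar f_j)\geq p(d_l-1)$ for every $j$, and $\eta^2\bar f_j=0$.

Now Lemma \ref{lem:flow} shows that $\eta$ has a linear slice. If $\delta<1$, it also gives $\ord_G\bar g=0$. This is impossible, since $\bar g\in\fn$.
\end{proof}

This will prove the first part of Theorem \ref{thm:main}. To exclude strict semistability we cut $X$ by two hyperplanes.

\begin{prop}\label{prop:induction}
Assume that $X$ is smooth, $n\geq 3$ and $\kappa=0$. If $r\geq 3$, assume also that all smooth complete intersections of dimension $n-2$ and multidegree $(d_1,\dots,d_c)$ are K-semistable. Then $X$ is a quadric hypersurface.
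\end{prop}

\begin{proof}
By Proposition \ref{prop:transversal}, we have $\delta=1$, and there are $\eta\in W$ and a linear form $y\in P$ with $v(y)=\mu$ and $\eta\bar y=1$.

\emph{Step 1: a smooth linear section.} For every constant vector field $\partial$ we have $\bar\partial\bar y=\partial y$. So \eqref{eq:action} and \eqref{eq:expand} show that $dy$ lies in the span of the $df_j$ along $Z$. In other words, the hyperplane $\{y=0\}$ is tangent to $X$ along $Z$. A hyperplane is tangent to $X$ at only finitely many points: along a curve of tangency, $dy$ would be a nonzero section of $\bigoplus_j\cO(1-d_j)$. Hence $Z$ is a point. For a general linear form $x$ we have $Q^0=\bC[\bar x]$, and
\[
X':=X\cap\{x=y=0\}
\]
is a smooth complete intersection of dimension $n-2$ and of the same multidegree, with $\omega_{X'}\cong\cO_{X'}(2-r)$.

The element $\bar x$ is nonzero in the domain $R^\circ$. By \eqref{eq:action}, $\eta$ descends to $R^\circ/(\bar x)$, which is therefore a polynomial ring in $\bar y$. So $\bar x,\bar y$ is a regular sequence in $R^\circ$. It follows that
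\[
\cC':=V(x,u^{-\mu}y)\subset\cC
\]
is a flat Gorenstein degeneration of the cone $C'$ over $X'$. Put
\[
A':=A_X(E)-\mu,\qquad\Sigma':=\Sigma(E)-\mu.
\]
By adjunction, the canonical module of $\cC'$ is generated by $u^{-A'}\omega_{C'}\wedge du$. By the computation in \eqref{eq:cut}, the filtration of $\cO(C')$ defined by $\cC'$ has $\Sigma$-invariant $\Sigma'$.

\emph{Step 2: we claim that}
\begin{equation}\label{eq:section}
A'\geq\frac{r-2}{n-1}\,\Sigma'.
\end{equation}
In degree $m$, the average weight of $R^\circ/(\bar x,\bar y)$ is $(\frac{\Sigma'}{n-1}+o(1))m$. Hence one of its bihomogeneous generators $h$ is not nilpotent and satisfies $\wt h/\deg h\leq\Sigma'/(n-1)$. Let $F$ be a component of the central fiber of the normalization of $\cC'$ on which $h$ does not vanish. Put $q:=\ord_Fu$. Then $q^{-1}\ord_F$ is the Gauss extension of a homogeneous valuation $\nu$ on $C'$ (see \cite[Section 4]{BHJ17}). This valuation dominates the filtration, and it agrees with it on a lift of $h$. So
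\[
\Sigma(\nu)\geq\Sigma',\qquad\lambda(\nu)\leq\frac{\Sigma'}{n-1}.
\]
A generator of the canonical module of $\cC'$ has order at most $0$ along $F$, because the conductor is effective. This reads $q(A_{C'}(\nu)+1)-1-qA'\leq 0$, so $A_{C'}(\nu)\leq A'$.

If $r\geq 3$, then $X'$ is K-semistable, and $A_{C'}(\nu)\geq\frac{r-2}{n-1}\Sigma(\nu)$. If $r\leq 2$, then $A_{C'}(\nu)=A_{X'}(\bar\nu)+(r-2)\lambda(\nu)\geq(r-2)\lambda(\nu)$. In both cases we obtain \eqref{eq:section}.

\emph{Step 3: the equality case.} By \eqref{eq:E} we have $A_X(E)=\frac r{n+1}\Sigma(E)$. Substituting this into \eqref{eq:section} gives $\mu\leq\frac2{n+1}\Sigma(E)$. Combining with Proposition \ref{prop:extension}(3), we get
\[
\frac k{n+1}\Sigma(E)=\Sigma(E)-A_X(E)\leq\sum_j\frac{d_j-1}{d_j}\,t_j\leq\frac k2\,\mu\leq\frac k{n+1}\Sigma(E).
\]
Hence $d_j=2$ and $t_j=\mu$ for all $j$.

Now let $\eta$ be any nonzero element of $W$, and put $\partial:=\eta/\bar x$. The $\partial\bar f_j$ are constants, and by \eqref{eq:expand} they are not all zero. A linear change of the $f_j$ gives another minimal admissible triple with the same $v$. So Proposition \ref{prop:extension}(4) shows that $\partial$ is not regular. Thus along some component $G$ of $\dv(\bar x)$, the field $\eta$ vanishes to order less than $\ord_G\bar x$. By Lemma \ref{lem:flow}, $\eta$ has a linear slice. Therefore $W$ is free, and Lemma \ref{lem:free} shows that $X$ is a quadric hypersurface.
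\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Suppose that $\delta(X)<1$ is computed by a divisor whose center is disjoint from $X_{\sing}$. Proposition \ref{prop:kappa0} gives $\kappa=0$, which contradicts Proposition \ref{prop:transversal}. The second statement follows from the first and Theorem \ref{thm:optimal}(1).

(2) We use induction on $n$. If $n=2$, then $X$ is a del Pezzo surface of degree $3$ or $4$. It has a KE metric \cite{Tia90} and a finite automorphism group, so it is K-stable. Let $n\geq 3$, and suppose that $X$ is not K-stable. By Theorem \ref{thm:optimal}(1) we are in the setting of Section \ref{sec:ambient}, and $\kappa=0$ by Proposition \ref{prop:kappa0}. If $r\geq 3$, then complete intersections of the same multidegree and of dimension $n-2$ are Fano of index $r-2$. They have dimension at least $k\geq 2$, and they satisfy \eqref{eq:small}. So the smooth ones are K-stable by induction. By Proposition \ref{prop:induction}, $X$ is a quadric hypersurface, a contradiction.
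\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (1) holds because $d_1\geq 2$. For (2), the multidegrees of Fano complete intersections of dimension $n$ correspond to the partitions of the integers $1\leq k\leq n$ into the parts $d_j-1$. If \eqref{eq:small} fails, then $k\leq k_0:=\lfloor n+1-n/(4\log n)\rfloor$. So the proportion of such multidegrees is at most $n\,p(k_0)/p(n)$, where $p$ is the partition function. This tends to $0$ by the Hardy-Ramanujan estimate $\log p(k)=\pi\sqrt{2k/3}+O(\log k)$. Smooth quadrics are homogeneous, and in the other cases the KE metrics exist by Theorem \ref{thm:main}(2) and \cite{CDS15, Tia15}.
\end{proof}

\begin{thebibliography}{LWX21}

\bibitem[AGP06]{AGP06} C. Arezzo, A. Ghigi, G. P. Pirola, \emph{Symmetries, quotients and K\"ahler-Einstein metrics}, J. Reine Angew. Math. 591 (2006).

\bibitem[AI20]{AI20} F. Ambro, A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020); arXiv:1901.09341.

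\bibitem[AZ22]{AZ22} H. Abban, Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi 10 (2022).

\bibitem[AZ23]{AZ23} H. Abban, Z. Zhuang, \emph{Seshadri constants and K-stability of Fano manifolds}, Duke Math. J. 172 (2023).

\bibitem[BC11]{BC11} S. Boucksom, H. Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. 147 (2011).

\bibitem[BHJ17]{BHJ17} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).

\bibitem[BJ20]{BJ20} H. Blum, M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

\bibitem[BX19]{BX19} H. Blum, C. Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. 190 (2019).

\bibitem[CDG26]{CDG26} L. Campo, K. DeVleming, T. Duarte Guerreiro, \emph{K-stability of complete intersections}, arXiv:2608.09293.

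\bibitem[CDS15]{CDS15} X. Chen, S. Donaldson, S. Sun, \emph{K\"ahler-Einstein metrics on Fano manifolds, I--III}, J. Amer. Math. Soc. 28 (2015).

\bibitem[FO18]{FO18} K. Fujita, Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).

\bibitem[Fuj19]{Fuj19} K. Fujita, \emph{K-stability of Fano manifolds with not small alpha invariants}, J. Inst. Math. Jussieu 18 (2019).

\bibitem[Hu26]{Hu26} Y. Hu, \emph{K-stability of a class of smooth Fano complete intersections}, arXiv:2610.03311.

\bibitem[Kaw07]{Kaw07} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. 167 (2007).

\bibitem[Kem78]{Kem78} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[KM98]{KM98} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Kol04]{Kol04} J. Koll\'ar, \emph{Seifert $\bG_m$-bundles}, arXiv:math/0404386.

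\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[K\"uc96]{Kuc96} O. K\"uchle, \emph{Multiple point Seshadri constants and the dimension of adjoint linear series}, Ann. Inst. Fourier 46 (1996).

\bibitem[Liu22]{Liu22} Y. Liu, \emph{K-stability of cubic fourfolds}, J. Reine Angew. Math. 786 (2022); arXiv:2007.14320.

\bibitem[LM25]{LM25} C. Li, M. Miao, \emph{On the volume of K-semistable Fano manifolds}, arXiv:2506.17420.

\bibitem[LWX21]{LWX21} C. Li, X. Wang, C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. 34 (2021).

\bibitem[LX19]{LX19} Y. Liu, C. Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. 168 (2019).

\bibitem[LXu26]{LXu26} K. Liu, H. Xu, \emph{K\"ahler-Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.

\bibitem[LXZ22]{LXZ22} Y. Liu, C. Xu, Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).

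\bibitem[OAI26]{OAI26} OpenAI, \emph{The ordinary-double-point gap in every dimension}, preprint (2026), github.com/openai/math.

\bibitem[Tia90]{Tia90} G. Tian, \emph{On Calabi's conjecture for complex surfaces with positive first Chern class}, Invent. Math. 101 (1990).

\bibitem[Tia15]{Tia15} G. Tian, \emph{K-stability and K\"ahler-Einstein metrics}, Comm. Pure Appl. Math. 68 (2015).

\bibitem[XZ26]{XZ26} C. Xu, Z. Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.

\bibitem[Zhu20]{Zhu20} Z. Zhuang, \emph{Birational superrigidity and K-stability of Fano complete intersections of index 1}, Duke Math. J. 169 (2020).

\end{thebibliography}

\end{document}
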